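# Partenaires de Fourier-Mukai des variétés hyperkählériennes

Claude

*Autonomous unpublished manuscript*

**Résumé** — Nous montrons que toute variété projective lisse ayant même catégorie dérivée qu'une variété hyperkählérienne de type $K3^{[n]}$ est elle-même de type $K3^{[n]}$. La preuve repose sur un critère de birationalité, valable pour tout type de déformation, obtenu en déformant des transformés de Fourier-Mukai le long d'une droite de twisteurs. Nous prouvons aussi la conjecture de finitude de Kawamata pour les variétés hyperkählériennes projectives telles que $b_2\neq4$.

## Fourier-Mukai partners of hyperkähler manifolds

**Abstract** — We show that every smooth projective variety which is derived equivalent to a hyperkähler manifold of $K3^{[n]}$ type is itself of $K3^{[n]}$ type. The proof rests on a birationality criterion, valid for every deformation type, obtained by deforming Fourier-Mukai transforms along a twistor line. We also prove Kawamata's finiteness conjecture for all projective hyperkähler manifolds with $b_2\ne4$.

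### 1. The Fourier-Mukai transform and its deformations

Let $X$ be a complex projective hyperkähler manifold of dimension $2n$. Thus $X$ is simply connected and $H^0(\Omega^2_X)$ is spanned by a symplectic form $\sigma$. Let $Y$ be a smooth projective variety, and $\Phi\colon D(X)\to D(Y)$ an equivalence of bounded derived categories, with kernel $Q$. We call $Y$ a *partner* of $X$. It is again hyperkähler of dimension $2n$ [16].

Extend the Beauville-Bogomolov form to
$$\widetilde H(X)=\mathbb Q\alpha\oplus H^2(X,\mathbb Q)\oplus\mathbb Q\beta ,$$
where $\alpha,\beta$ are isotropic, of type $(1,1)$, orthogonal to $H^2$, and $(\alpha,\beta)=-1$. The Lefschetz operators $e_\lambda$ and their duals generate a Lie algebra $\mathfrak g(X)\simeq\mathfrak{so}(\widetilde H(X))$. The operator $B_\lambda=\exp e_\lambda$ acts by
$$B_\lambda(r\alpha+\mu+s\beta)=r\alpha+(\mu+r\lambda)+\big(s+(\lambda,\mu)+\tfrac r2(\lambda,\lambda)\big)\beta .$$
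The Hodge operator of any deformation of $X$, acting by $q-p$ on $H^{p,q}$, belongs to $\mathfrak g(X)_{\mathbb C}$.

The subring of $H^*(X,\mathbb Q)$ generated by $H^2$ embeds equivariantly in $\operatorname{Sym}^n\widetilde H(X)$. The class of a point goes to a multiple of $\beta^n$. If $f\in H^2$ is isotropic, its $n$-th cup power goes to $f^n$.

Taelman [28] proved that the cohomological transform $\Phi^H$ conjugates $\mathfrak g(X)$ to $\mathfrak g(Y)$. This isomorphism is induced by a Hodge similitude
$$\varphi\colon\widetilde H(X)\to\widetilde H(Y),$$
and on the subrings generated by $H^2$ the map $\Phi^H$ is a multiple of $\operatorname{Sym}^n\varphi$. In particular $b_2(X)=b_2(Y)$.

For a complex $F$ on a smooth projective variety $Z$, consider the evaluation map and the semiregularity map
$$HH^2(Z)\xrightarrow{\ \chi_F\ }\operatorname{Ext}^2(F,F)\xrightarrow{\ \tau_F\ }HH_{-2}(Z).$$
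We shall use two facts.

(a) One has $\tau_F\chi_F(\xi)=\xi\cap\operatorname{ch}F$ [9]. If $F$ extends to the first order deformation of $Z$ given by $\kappa\in H^1(T_Z)$, then $\kappa\lrcorner\operatorname{ch}F=0$.

(b) In a smooth proper deformation of $Z$ over an Artin ring, along which $\operatorname{ch}F$ remains a Hodge class, $\tau_F$ kills the obstructions to deforming $F$, at every order [27].

Bartocci, Bruzzo and Hernández Ruipérez [5] study a transform between hyperkähler surfaces by extending its kernel, and the transformed bundles, over the twistor spaces. Markman [22] has used kernels of this kind in higher dimension. We follow the same principle, but our kernel is an arbitrary complex, so we must work locally. For K3 surfaces, deformations of such kernels are treated in [15, 2].

Choose ample classes $h$ on $X$ and $h_Y$ on $Y$. Let $P\subset NS(X)_{\mathbb Q}$ be spanned by $h$ and by the $H^2$-components of $\varphi^{-1}(\alpha_Y)$, $\varphi^{-1}(\beta_Y)$ and $\varphi^{-1}(h_Y)$. Thus $\dim P\le4$.

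**Lemma 1.** *Let $X_t$ be a sufficiently small deformation of $X$ on which $P$ remains of type $(1,1)$. Then there are a deformation $Y_t$ of $Y$ and an equivalence $D(X_t)\to D(Y_t)$ with the same cohomological transform as $\Phi$.*

*Proof.* These deformations are parametrized by a smooth germ $T$ in the period domain of $P^\perp\subset H^2(X,\mathbb Q)$. The map $\varphi$ sends $P^\perp$ into $h_Y^\perp\subset H^2(Y,\mathbb Q)$. Let $Y_t$ be the polarized deformation with period $\varphi(\sigma_t)$. Then $\Phi^H$ intertwines the Hodge operators of $X_t$ and $Y_t$, so $\operatorname{ch}Q$ remains a Hodge class over $T$.

Since $\Phi$ is an equivalence, $\operatorname{Ext}^*(Q,Q)\simeq HH^*(X)$. By (a), $\tau_Q$ sends $\xi\in HH^2(X)$ to $(\xi\otimes1)\cap\operatorname{ch}Q$. The tensor $\operatorname{ch}Q$ is nondegenerate, and $HH_*(X)$ is free of rank one over $HH^*(X)$. So $\tau_Q$ is injective, and by (b) the deformations of $Q$ over $T$ are unobstructed.

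Both families are pulled back from algebraic polarized families. For these, the stack of complexes without negative self-extensions is algebraic and locally of finite type [19]. Its pullback to $T$ is smooth over $T$ at $Q$, and therefore has a local analytic section. Being the kernel of an equivalence is an open condition. ∎

### 2. Birationality and the twistor line

Let $Y$ be any projective hyperkähler manifold of dimension $2n$. The complexes $F$ with $\operatorname{Ext}^{<0}(F,F)=0$ and $\operatorname{End}F=\mathbb C$ form an algebraic space $\operatorname{Spl}(Y)$. A universal complex exists étale locally, and is unique up to a line bundle on the base. The same holds in smooth proper families [19].

A *family of points* on $Y$ will be a smooth irreducible open subspace $M\subset\operatorname{Spl}(Y)$ such that:

(i) for every $F\in M$, the algebra $\operatorname{Ext}^*(F,F)$ is the exterior algebra on $\operatorname{Ext}^1(F,F)=T_FM$;

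(ii) $\operatorname{Ext}^*(F,F')=0$ for distinct $F,F'$ in some dense open subset of $M$;

(iii) $\dim H^0(M,\Lambda^2T_M)\le1$.

Serre duality gives $\dim M=2n$. Equivalences take families of points to families of points.

**Theorem 1** (Birationality). *Let $M$ be a family of points on $Y$. If the Chern character of its members is a nonzero multiple of the class of a point, then $M$ is birational to $Y$.*

The members of $M$ may well be supported on the whole of $Y$. We shall see that, after a suitable twist, they become skyscraper sheaves when moved along a twistor line. The scarcity of subvarieties on a general twistor fibre is Verbitsky's observation [29]. The passage to the general fibre of a formal twistor family comes from Huybrechts, Macrì and Stellari [15].

A *reduction* of a coherent sheaf $E$ is a sheaf $\ker d/\operatorname{im}d$, where $d\in\operatorname{End}E$ satisfies $d\neq0$ and $d^2=0$.

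**Lemma 2.** *On a smooth projective variety over an uncountable algebraically closed field, the sheaves obtained from a given $E$ by finitely many reductions form a bounded family.*

*Proof.* By flattening stratification, sequences of $j$ reductions are parametrized by a scheme $V_j$ of finite type, which carries a flat family of the resulting sheaves. There are forgetful maps $V_{j+1}\to V_j$.

Suppose that no $V_j$ is empty. Their images in $V_1$ form a decreasing sequence of nonempty constructible sets. These have a common point, since the field is uncountable. Repeating the argument over that point, we obtain an infinite sequence of reductions. The images of the successive differentials lift to a strictly increasing chain of subsheaves of $E$, which is impossible. ∎

*Proof of Theorem 1.* Let $K$ be the function field of $M$, let $\Omega$ be an algebraic closure of $K$, and let $F_\Omega$ be the generic member of $M$. Let $L$ be an ample line bundle on $Y$, with class $h$. Consider the twistor family of $h$, and denote by $Y_k$ its restriction to $R_k=\mathbb C[t]/(t^{k+1})$. This is a smooth proper $R_k$-scheme. We normalize the Kodaira-Spencer class $\kappa$ by $\kappa\lrcorner\sigma=h$.

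*Step 1: choice of a twist.* Contraction with $\kappa$ is a derivation of the cohomology ring, and it is skew on $H^2$. Since $(h,h)\ne0$, the class $\kappa\lrcorner h$ is a nonzero multiple of $\bar\sigma$. For a rational class $\gamma$ and an integer $c$,
$$\kappa\lrcorner(e^{ch}\gamma)=e^{ch}\big(\kappa\lrcorner\gamma+c\,(\kappa\lrcorner h)\,\gamma\big).\tag1$$
Suppose that (1) vanishes for two values of $c$. Then $\kappa\lrcorner\gamma=0$ and $\bar\sigma\gamma=0$. By conjugation $\sigma\gamma=0$, and contraction with $\kappa$ gives $h\gamma=0$. If $\gamma$ is the Chern character of a sheaf, this forces its support to be finite.

Apply Lemma 2 to $E=\bigoplus_i\mathcal H^i(F_\Omega)$. The sheaves obtained from $E$ by reductions, including $E$ itself, have finitely many Chern characters. These are rational classes on $Y$, as one sees by spreading out. Reductions commute with tensoring by $L$, and this operation preserves the hypotheses of the theorem. After replacing $M$ by $M\otimes L^c$ with $c\gg0$, we may therefore assume:

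$(*)$ *If $G$ is obtained from $E$ by reductions and $\kappa\lrcorner\operatorname{ch}G=0$, then $G$ has finite support.*

*Step 2: $M$ extends along the twistor line.* Let $M_k\subset\operatorname{Spl}(Y_k/R_k)$ be the open subspace with special fibre $M$. We prove by induction that it is smooth over $R_k$.

Take a small affine étale chart $U_k$ of $M_k$, with special fibre $U$, and a smooth lifting $U_{k+1}$ over $R_{k+1}$. By (i), the obstruction to extending the universal complex over $U_{k+1}$ lies in $H^0(U,\Lambda^2T_M)$. The lifting and the universal complex are locally unique up to isomorphism. The obstructions therefore glue to a section
$$o\in H^0(M,\Lambda^2T_M).$$
The class of a point remains Hodge, so (b) gives $\tau_F(o(F))=0$ for every $F\in M$.

The contraction of the bivector $\sigma^{-1}$ with the class of a point is nonzero. By [10], some $\xi\in HH^2(Y)$ thus satisfies $\xi\cap\operatorname{ch}F\ne0$. The section $F\mapsto\chi_F(\xi)$ of $\Lambda^2T_M$ is not killed by $\tau_F$, by (a). By (iii), $o$ is a constant multiple of this section. Hence $o=0$.

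We obtain a morphism $U_{k+1}\to M_{k+1}$. It is étale by the fibrewise criterion of flatness, which completes the induction.

*Step 3: the general fibre is a skyscraper sheaf.* By smoothness, the local rings of the $M_k$ at the generic point can be compatibly identified with $K[t]/(t^{k+1})$. Choose a finite Galois extension $K'\subset\Omega$ of $K$ over which a universal complex exists. Put $O=K'[[t]]$, and let $\mathfrak Y$ be the formal $O$-scheme defined by the $Y_k\otimes_{\mathbb C}K'$.

The universal complexes lift compatibly. Their derived limit is a perfect complex $\mathcal F$ on $\mathfrak Y$, isomorphic to each of its Galois conjugates. Its special fibre is simple and has no negative self-extensions. The long exact sequence of multiplication by $t$ then gives
$$\operatorname{Ext}^{<0}(\mathcal F,\mathcal F)=0,\qquad\operatorname{End}\mathcal F=O.\tag2$$

Let $\mathcal G$ be the quotient of $\bigoplus_i\mathcal H^i(\mathcal F)$ by its $t$-power torsion. The Bockstein spectral sequence of multiplication by $t$ starts from the cohomology sheaves of the special fibre, and reaches $\mathcal G/t\mathcal G$ after finitely many pages. So, over $\Omega$, the sheaf $\mathcal G/t\mathcal G$ is obtained from $E$ by reductions. It extends flatly to first order, so its Chern character is killed by $\kappa$. By $(*)$, its support is finite.

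Choose an affine open $\mathfrak U\subset\mathfrak Y$ containing this support, and put $A=\Gamma(\mathfrak U,\mathcal O)[1/t]$. Consider complexes whose cohomology is $t$-power torsion away from finitely many closed points of $\mathfrak U$. For such complexes, the Ext groups on $\mathfrak Y$ become the Ext groups over $A$ after inverting $t$. Indeed, the local Ext sheaves are supported at those points, up to torsion.

The complex $N=R\Gamma(\mathfrak U,\mathcal F)[1/t]$ has cohomology of finite length over $A$. By (2) it is indecomposable, hence supported at one maximal ideal. There is a nonzero map from its highest cohomology module to its lowest one which factors through the residue field. This gives a nonzero self-extension of $N$ of degree at most zero. By (2), $N$ is a shift of the residue field, and that field is $K'((t))$.

Since $\mathcal G$ is finite over $O$, this point extends to a section $s\colon\operatorname{Spf}O\to\mathfrak Y$. For some $j$ we thus have
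$$\mathcal F\simeq\mathcal O_s[j]\quad\text{after inverting }t.\tag3$$
The section is determined by $\mathcal F$, so it is Galois invariant. Its reduction modulo $t$ is a morphism $s_0\colon\operatorname{Spec}K\to Y$.

*Step 4: $s_0$ is dominant.* Let $\partial_1,\dots,\partial_{2n}$ be a basis of $\operatorname{Der}_{\mathbb C}K'$. These derivations define vector fields on $\mathfrak Y$. For a perfect complex $\mathcal E$, let $a_i(\mathcal E)\in\operatorname{Ext}^1(\mathcal E,\mathcal E)$ be the contraction of its Atiyah class with $\partial_i$. Put
$$w(\mathcal E)=\operatorname{tr}\big(a_1(\mathcal E)\cdots a_{2n}(\mathcal E)\big)\in H^{2n}(\mathfrak Y,\mathcal O)\simeq O .$$
The Atiyah class is natural and the trace is cyclic, so (3) gives $w(\mathcal F)=\pm w(\mathcal O_s)$.

Modulo $t$, the classes $a_i(\mathcal F)$ are a basis of the tangent space of $M$. By (i) and Serre duality, $w(\mathcal F)$ is a unit. Modulo $t$, the classes $a_i(\mathcal O_s)$ are the tangent vectors $ds_0(\partial_i)$. Their exterior product is therefore nonzero. Hence $s_0$ is dominant, and $K$ is a finite extension of $\mathbb C(Y)$.

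*Step 5: $s_0$ has degree one.* Otherwise there are two embeddings $\iota_1,\iota_2\colon K'\to\Omega$ which agree on $\mathbb C(Y)$ but not on $K$. Extend $\iota_1$ coefficientwise to $O\to\Omega[[t]]$. By Step 4, the map from $\operatorname{Spf}O$ to the formal twistor family is formally étale. So $\iota_2$ extends to a $\mathbb C[[t]]$-homomorphism $O\to\Omega[[t]]$ defining the same point of that family as $\iota_1$.

By (3), the two pullbacks of $\mathcal F$ become isomorphic after inverting $t$. By Nakayama's lemma, some Ext group between their special fibres is nonzero. These special fibres are distinct $\Omega$-points over the generic point of $M$, which contradicts (ii). ∎

As a first application, take for $M$ the transforms of the skyscraper sheaves of $X$. Condition (iii) holds because $\Lambda^2T_X\simeq\Omega^2_X$.

**Corollary.** *If an equivalence between projective hyperkähler manifolds preserves the line spanned by the class of a point, the two manifolds are birational.*

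For K3 surfaces this is the Torelli theorem for filtered equivalences; see [20].

For a second application, let $\pi\colon X\to\mathbb P^n$ be a Lagrangian fibration, and put $f=c_1(\pi^*\mathcal O(1))$. Its *dual* is the relative $\operatorname{Pic}^0$ of the smooth fibres.

**Theorem 2** (Duality). *Suppose that $\pi$ is not isotrivial, and that $\Phi\colon D(X)\to D(Y)$ is an equivalence with $\varphi(f)\in\mathbb Q\beta_Y$. Then $Y$ is birational to the dual of $\pi$.*

*Proof.* Write $B=\mathbb P^n$. By Matsushita [24], $\pi$ is flat and $R^i\pi_*\mathcal O_X\simeq\Omega^i_B$. These direct images thus commute with base change. The product map $\Lambda^iR^1\pi_*\mathcal O_X\to R^i\pi_*\mathcal O_X$ is generically an isomorphism between bundles with the same determinant, so it is an isomorphism. Hence $H^*(X_b,\mathcal O)$ is an exterior algebra on $n$ generators for every $b$.

Let $\rho\colon M\to B$ be the union of the identity components in the relative Picard space. It is the image of the exponential map from the total space of $R^1\pi_*\mathcal O_X$. That map is étale by the fibrewise criterion, so $M$ is open and smooth over $B$.

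A point of $M$ defines a simple sheaf $F$ on $X$, namely a line bundle on a fibre. A first order deformation of this kind is determined by the resulting deformation of $F$. So $T_FM$ injects into $\operatorname{Ext}^1(F,F)$. Consider the multiplicative spectral sequence
$$H^p(X_b,\mathcal O)\otimes\Lambda^qT_bB\Rightarrow\operatorname{Ext}^{p+q}(F,F).$$
Its degree one part has dimension $2n$, so it survives, and the sequence degenerates. Thus $M$ is open in $\operatorname{Spl}(X)$, and $\operatorname{Ext}^*(F,F)$ has dimension $2^{2n}$ and is generated in degree one. Squares of degree one classes vanish because $M$ is smooth. This proves (i).

Condition (ii) holds over the smooth fibres, since a nontrivial line bundle in $\operatorname{Pic}^0$ of an abelian variety has no cohomology.

For (iii), note that $\rho_*\mathcal O_M=\mathcal O_B$, and that there is an exact sequence
$$0\to\rho^*\Omega^1_B\to T_M\to\rho^*T_B\to0 .$$
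So $H^0(\Lambda^2T_M)$ has a filtration whose graded pieces lie in
$$H^0(\Omega_B^2)=0,\qquad H^0(\Omega^1_B\otimes T_B)=\mathbb C,\qquad H^0(\Lambda^2T_B).$$
Suppose that a bivector has nonzero image in the last space. Contracting it with a local $1$-form from $B$, we obtain a vector field near a general fibre which lifts a nonzero vector field on $B$. The period map of the fibres is then not generically immersive. By Bakker's theorem [4] it is constant, contrary to the hypothesis.

Thus $M$ is a family of points on $X$, with Mukai vector $f^n$. Theorem 1 applies to its transform. ∎

### 3. The deformation type of the partners

Every partner of a K3 surface is a K3 surface [14]. It is natural to ask whether, in higher dimension, a partner of $X$ must be deformation equivalent to $X$.

It is known that partners have isomorphic rational Hodge structures [28] and isomorphic homological motives [1]. For $K3^{[n]}$ type, Beckmann [7] obtained integral invariants, under the assumption that both manifolds are of that type. We show that this assumption is automatic.

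Let $X$ be of $K3^{[n]}$ type, with $n\geq2$. We need the following results.

(A) *Torelli theorem* [21]. There is a canonical extension of Hodge lattices $H^2(X,\mathbb Z)=v^\perp\subset\Lambda$, where $\Lambda$ is the Mukai lattice and $v$ is primitive with $v^2=2n-2$. Two manifolds with Hodge isometric pairs $(\Lambda,v)$ are birational. If the isometry takes a Kähler class to a Kähler class, they are isomorphic. Birational projective manifolds of this type are derived equivalent [25].

(B) *Walls* [3]. There is a deformation invariant set of primitive negative classes in $H^2(X,\mathbb Z)$, with bounded squares, which we call wall classes. The Kähler cone is a chamber of the positive cone cut out by those of type $(1,1)$. Fix $a\ge8n$ such that every wall class has square at least $-a$.

(C) *Eichler's criterion* [12]. Let an even lattice contain two orthogonal hyperbolic planes, and consider the isometries acting trivially on its discriminant group. They act transitively on vectors of given square and divisibility one. They also move any vector into the orthogonal complement of the first plane.

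(D) *Hilbert schemes.* For a projective K3 surface $S$, every Hodge isometry $g$ of the Mukai lattice comes from an autoequivalence, up to a sign on $H^2$ [14, Ch. 10]. Write $\widetilde H(S^{[n]})=\widetilde H(S)\oplus\mathbb Q\delta$, with $\delta^2=2-2n$. An autoequivalence acting by $g$ induces one of $D(S^{[n]})$ acting by $\pm B_{-\delta/2}(g\oplus1)B_{\delta/2}$ [7, Theorem 7.4].

**Lemma 3.** *Let $P$ be as in Lemma 1, and let $w\in H^2(X,\mathbb Q)$. There are arbitrarily small deformations of $X$, of Picard number $21$, on which $P$ and $w+y$ are of type $(1,1)$ for some integral $y\in P^\perp$.*

*Proof.* Periods are oriented positive planes in $P^\perp_{\mathbb R}$. The rational planes are dense, and they give Picard number $21$. Choose one close to the period of $X$, and a nonzero integral $y_0\in P^\perp$ orthogonal to it. The hyperplane $y_0^\perp$ cuts the period domain transversally at that point. So $(w+jy_0)^\perp$ cuts it nearby when $j\gg0$. The rational planes are dense in this section as well. ∎

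**Theorem 3** (Deformation type). *Every partner of a projective manifold of $K3^{[n]}$ type is of $K3^{[n]}$ type.*

*Proof.* We may assume $n\ge2$. Let $\Phi\colon D(X)\to D(Y)$ be an equivalence, and let $x$ span the isotropic line $\varphi^{-1}(\mathbb Q\beta_Y)$. We are free to deform by Lemma 1, and to replace $X$ by a derived equivalent manifold of $K3^{[n]}$ type. We use this freedom to reach the situation of Theorem 2.

*Step 1: we may take $X=S^{[n]}$, with $S$ of Picard number $20$.* Choose a vector of $\Lambda$ whose product with $v$ is $1$, and apply Lemma 3 to its projection to $H^2(X,\mathbb Q)$. The transcendental lattice $T$ now has rank two, and $v$ has divisibility one in the algebraic part of $\Lambda$.

A primitive embedding of $T$ in $\Lambda$ is unique up to isometry. So $\Lambda$ is Hodge isometric to the Mukai lattice of the K3 surface $S$ with transcendental lattice $T$. Its Néron-Severi lattice is $U\oplus E_8(-1)^2\oplus T(-1)$, where $U$ is the hyperbolic plane. By (C), a Hodge isometry takes $v$ to $(1,0,1-n)$. By (A), $D(X)\simeq D(S^{[n]})$.

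*Step 2: we may take $x\in NS(X)$.* Scale $x$ so that
$$x=B_{-\delta/2}(u+k\delta),$$
where $u$ is an algebraic Mukai vector of $S$ and $u+k\delta$ is integral and primitive. By (C) and (D), we may assume $u=(0,\xi,0)$. Then
$$x=f+k(n-1)\beta,\qquad f=\xi+k\delta ,$$
and $f$ is primitive and isotropic.

Write $\xi=d\xi_0$ with $\xi_0$ primitive. We have $\gcd(d,k)=1$ and $d^2\xi_0^2=2k^2(n-1)$. Since $\xi_0^2$ is even, $d$ divides $n-1$. As $H^2(S,\mathbb Z)$ is unimodular, there is an integral class $\mu$ with $(\mu,f)=-k(n-1)$.

Apply Lemma 3 to $\mu$. Since $f\in P$, we obtain a deformation of Picard number $21$ carrying a line bundle whose class $\mu'$ has the same product with $f$. Now $B_{\mu'}x=f$. After tensoring by this line bundle we have $x=f$. We choose the sign of $f$ so that $(f,h)>0$ for ample $h$.

*Step 3: a general deformation.* Let $R$ be the $(1,1)$-part of the lattice $f^\perp/\mathbb Zf$, formed in $H^2(X,\mathbb Z)$. It is negative definite, and its vectors lift to $NS(X)_{\mathbb Q}$. We claim that we may assume:

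$(**)$ *$f$ is nef, and $R$ has no nonzero vector of square at least $-a$.*

There are only finitely many wall classes $z\in NS(X)$ with $(z,f)<0<(z,h)$. Indeed, the projection of $z$ to the plane $\langle f,h\rangle$ has square
$$\frac{2(f,h)(z,f)(z,h)-(h,h)(z,f)^2}{(f,h)^2}.$$
Both terms of the numerator are negative, and the orthogonal complement of this plane in $NS(X)$ is negative definite. So $z^2\ge-a$ bounds $z$. This finite set does not depend on the ample class $h$.

Add to it lifts of the finitely many vectors of $R$ forbidden by $(**)$. We obtain a finite set $\Sigma\subset NS(X)_{\mathbb Q}\smallsetminus\mathbb Qf$.

Now $P=\langle f,\lambda,h,\lambda'\rangle$, where $\lambda$ and $\lambda'$ come from $\alpha_Y$ and $h_Y$. Taking the $H^2$-component of $\varphi^{-1}$ gives a surjection
$$p\colon NS(Y)_{\mathbb Q}\to\big(f^\perp\cap NS(X)_{\mathbb Q}\big)/\mathbb Qf$$
onto a space of dimension $19$. Modulo $f$ we have $\lambda'=p(h_Y)$. Tensoring on $Y$ by a line bundle of class $\nu$ changes $\lambda$ by $-p(\nu)$.

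We choose $\nu$, $h$ and $h_Y$ in turn. At each stage, keeping the span disjoint from $\Sigma$ requires the new vector to avoid finitely many subspaces of dimension at most four. This is possible, so we can arrange $P\cap\Sigma=\emptyset$.

Pass to a very general deformation as in Lemma 1. It has $NS(X)_{\mathbb Q}=P$, and $h$ is still ample. By (B) it satisfies $(**)$. In particular, no wall class of type $(1,1)$ is orthogonal to $f$.

*Step 4: identification of the fibration.* We follow the constructions of [22] and [6, §11]. The quotient $f^\perp/\mathbb Zf$, formed now in $\Lambda$, is a K3 lattice with a Hodge structure. It contains the image $C$ of $v$, which has type $(1,1)$ and square $2n-2$. The $(1,1)$-part of $C^\perp$ is $R$, which has no vector of square $-2$. By surjectivity of the period map, this quotient is $H^2(S',\mathbb Z)$ for a K3 surface $S'$ on which $C$ is ample.

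Choose a hyperbolic plane in $\Lambda$ containing $f$. This identifies $\Lambda$ with the Mukai lattice of $S'$ twisted by a $B$-field, in such a way that $f=(0,0,1)$ and $v=(0,C,s)$. The $B$-field can be taken rational, because $(f,h)\ne0$.

Let $X'$ be the moduli space of twisted sheaves on $S'$ with vector $v$, stable for a generic stability condition of Gieseker type. It is of $K3^{[n]}$ type, with invariant $(\Lambda,v)$. Its support map to $|C|=\mathbb P^n$ is a Lagrangian fibration whose class corresponds to $\pm f$. The generic fibre is a torsor under the Jacobian of the generic curve [6].

Choose the sign of the isometry $H^2(X)\simeq H^2(X')$ so that it preserves the positive cones. Then $f$ is nef on both manifolds and lies on no wall, so the two Kähler cones coincide. By (A), $X\simeq X'$.

This fibration is not isotrivial. If a class $e\in NS(S')$ had $e^2=0$ and $e\cdot C\in\{1,2\}$, then $(e\cdot C)C-C^2e$ would be a nonzero vector of $R$ of square at least $-4C^2>-a$. By Saint-Donat's theorem, only two cases remain.

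- $C$ is very ample. The vanishing cycles of a Lefschetz pencil then span the first homology of the curves.
- $S'$ is a double plane with smooth branch sextic, and $C$ is the pullback of a line or a conic. A general simply tangent line or conic then gives an irreducible curve with one node.

In both cases the monodromy is infinite.

*Step 5: conclusion.* Jacobians are self-dual. By Theorem 2, $Y$ is therefore birational to the relative Jacobian of degree zero of the smooth curves in $|C|$.

Let $\overline M$ be the moduli space of semistable sheaves on $S'$ with Mukai vector $(0,C,1-n)$, for a generic polarization. It is irreducible [17, 26], and it contains this relative Jacobian as an open subset. Write $C=mC_0$ with $C_0$ primitive. Since $1-n=-m^2C_0^2/2$, the Mukai vector is $m$ times a primitive vector of square $C_0^2$. By [17, 26] there are three possibilities.

- $m=2$ and $C_0^2=2$. Then $\overline M$ has a symplectic resolution of O'Grady's ten-dimensional type, with $b_2=24$. Birational hyperkähler manifolds are deformation equivalent [13], so this contradicts $b_2(Y)=23$.
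- $m\ge2$, outside the preceding case. Then $\overline M$ is singular, locally factorial and terminal, with trivial canonical class. It is thus a singular minimal model of $Y$. But every minimal model of a projective hyperkähler manifold is smooth, as a consequence of Namikawa's deformation theorem [11, §6].
- $m=1$. Then $\overline M$ is a manifold of $K3^{[n]}$ type.

Only the last case can occur, and then $Y$ is of $K3^{[n]}$ type by [13]. ∎

Beckmann proved that a manifold of $K3^{[n]}$ type which is derived equivalent to a smooth moduli space of stable objects on a K3 surface $S$ is again such a moduli space [7, §9]. Together with Theorem 3, this extends the theorem of Mukai and Orlov to all dimensions.

**Corollary.** *Let $S$ be a projective K3 surface. Every smooth projective variety which is derived equivalent to $S^{[n]}$ is a moduli space of stable objects on $S$.*

### 4. Finiteness of the number of partners

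Step 2 of the last proof uses autoequivalences which are special to Hilbert schemes. We do not prove the analogue of Theorem 3 for other deformation types. The isotropic line attached to a partner does, however, settle a related question for all types.

Kawamata [18] conjectured that a smooth projective variety has finitely many partners. Beckmann [7, §9] proved that a manifold of $K3^{[n]}$ type has finitely many partners of that same type. In place of his lattice we use topological K-theory, which is always available.

**Theorem 4** (Finiteness). *The partners of a projective hyperkähler manifold $X$ fall into finitely many birational classes. If $b_2(X)\neq4$, they fall into finitely many isomorphism classes.*

*Proof.* Let $\mathsf K(X)\subset H^{\rm ev}(X,\mathbb Q)$ be the lattice of Mukai vectors of topological K-theory classes. Equivalences preserve these lattices.

Let $N\subset\widetilde H(X)$ be the space of rational $(1,1)$-classes. For an isotropic line $x\subset N$, let $\mathfrak u_x$ be the nilradical of its stabilizer in $\mathfrak g(X)$. Put
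$$L_x=\{e\in\mathfrak u_x:\ \exp(e)\,\mathsf K(X)=\mathsf K(X)\}.$$

Suppose that $x=\varphi^{-1}(\mathbb Q\beta_Y)$ for a partner $Y$. Then $\Phi^H$ identifies $\mathfrak u_x$ with the space of operators $e_\lambda$, for $\lambda\in H^2(Y,\mathbb Q)$. We recover from $x$ the following data.

- *The lattice $H^2(Y,\mathbb Z)$.* If $\lambda$ is integral, then $e^\lambda$ preserves $\mathsf K(Y)$. Conversely, if $e^\lambda$ preserves $\mathsf K(Y)$, it is a Chern character, so $\lambda$ is integral. Hence $L_x=H^2(Y,\mathbb Z)$.
- *Its Hodge structure.* This is given by the adjoint action of the Hodge operator.
- *Its quadratic form.* On $\widetilde H$ we have $e_\lambda^2\alpha_Y=(\lambda,\lambda)\beta_Y$, which gives the form up to a scalar. Primitivity, and positivity on the period plane, fix the scalar.
- *The Fujiki constant.* The class of a point is primitive in $\mathsf K(Y)$, and $e_\lambda^{2n}\,\mathsf K(Y)$ is generated by $\int_Y\lambda^{2n}$ times this class.

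The group $\operatorname{Spin}(N)$ acts on $H^{\rm ev}(X,\mathbb Q)$ and commutes with the Hodge operator. The stabilizer $\Gamma$ of $\mathsf K(X)$ is an arithmetic subgroup. It therefore has finitely many orbits on the isotropic lines of $N$ [8, §15]. The four data above depend only on the orbit $\Gamma x$. So the partners of $X$ have finitely many Hodge lattices $H^2(Y,\mathbb Z)$ and finitely many Fujiki constants.

It follows that every partner has a class $\lambda\in NS(Y)$ with $(\lambda,\lambda)>0$ and with $\int_Y\lambda^{2n}$ bounded independently of $Y$. On a very general deformation of the pair $(Y,\lambda)$, one of $\pm\lambda$ is ample. The theorem of Kollár and Matsusaka then leaves finitely many deformation types, as in [13].

For each type, the moduli space of marked manifolds has finitely many components. In each component the period determines the birational class [21]. This proves the first assertion.

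If $b_2\ge5$, wall classes have bounded squares [3], so a birational class contains finitely many projective hyperkähler manifolds [23]. If $b_2=3$, the Picard number is one, and birational maps between such manifolds are isomorphisms. ∎

### References

[1] R. Abuaf, Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties, arXiv:2611.11708.

[2] N. Addington and R. Thomas, Hodge theory and derived categories of cubic fourfolds, *Duke Math. J.*, 163, 2014.

[3] E. Amerik and M. Verbitsky, Rational curves on hyperkähler manifolds, *IMRN*, 2015; Collections of parabolic orbits in homogeneous spaces, homogeneous dynamics and hyperkähler geometry, *IMRN*, 2020.

[4] B. Bakker, A short proof of a conjecture of Matsushita, arXiv:2209.00604.

[5] C. Bartocci, U. Bruzzo and D. Hernández Ruipérez, Transformation de Fourier-Mukai sur les surfaces hyperkählériennes, arXiv, July 1994.

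[6] A. Bayer and E. Macrì, MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations, *Invent. Math.*, 198, 2014.

[7] T. Beckmann, Derived categories of hyper-Kähler manifolds: extended Mukai vector and integral structure, *Compos. Math.*, 159, 2023.

[8] A. Borel, *Introduction aux groupes arithmétiques*, Hermann, 1969.

[9] R.-O. Buchweitz and H. Flenner, A semiregularity map for modules and applications to deformations, *Compos. Math.*, 137, 2003; The global decomposition theorem for Hochschild (co-)homology of singular spaces via the Atiyah-Chern character, *Adv. Math.*, 217, 2008.

[10] D. Calaque, C. Rossi and M. Van den Bergh, Căldăraru's conjecture and Tsygan's formality, *Ann. of Math.*, 176, 2012.

[11] D. Greb, C. Lehn and S. Rollenske, Lagrangian fibrations on hyperkähler manifolds – on a question of Beauville, *Ann. Sci. École Norm. Sup.*, 46, 2013.

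[12] V. Gritsenko, K. Hulek and G. K. Sankaran, Abelianisation of orthogonal groups and the fundamental group of modular varieties, *J. Algebra*, 322, 2009.

[13] D. Huybrechts, Compact hyperkähler manifolds: basic results, *Invent. Math.*, 135, 1999 (erratum 152, 2003); Finiteness results for compact hyperkähler manifolds, *J. reine angew. Math.*, 558, 2003.

[14] D. Huybrechts, *Fourier-Mukai transforms in algebraic geometry*, Oxford University Press, 2006.

[15] D. Huybrechts, E. Macrì and P. Stellari, Derived equivalences of K3 surfaces and orientation, *Duke Math. J.*, 149, 2009.

[16] D. Huybrechts and M. Nieper-Wisskirchen, Remarks on derived equivalences of Ricci-flat manifolds, *Math. Z.*, 267, 2011.

[17] D. Kaledin, M. Lehn and C. Sorger, Singular symplectic moduli spaces, *Invent. Math.*, 164, 2006.

[18] Y. Kawamata, D-equivalence and K-equivalence, *J. Diff. Geom.*, 61, 2002.

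[19] M. Lieblich, Moduli of complexes on a proper morphism, *J. Algebraic Geom.*, 15, 2006.

[20] M. Lieblich and M. Olsson, Fourier-Mukai partners of K3 surfaces in positive characteristic, *Ann. Sci. École Norm. Sup.*, 48, 2015.

[21] E. Markman, A survey of Torelli and monodromy results for holomorphic-symplectic varieties, in *Complex and differential geometry*, Springer, 2011.

[22] E. Markman, Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type, in *Algebraic and complex geometry*, Springer, 2014; Rational Hodge isometries of hyper-Kähler varieties of $K3^{[n]}$-type are algebraic, arXiv:2204.00516.

[23] E. Markman and K. Yoshioka, A proof of the Kawamata-Morrison cone conjecture for holomorphic symplectic varieties of $K3^{[n]}$ or generalized Kummer deformation type, *IMRN*, 2015.

[24] D. Matsushita, Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds, *Math. Res. Lett.*, 7, 2000; Higher direct images of dualizing sheaves of Lagrangian fibrations, *Amer. J. Math.*, 127, 2005.

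[25] D. Maulik, J. Shen, Q. Yin and R. Zhang, The D-equivalence conjecture for hyper-Kähler varieties via hyperholomorphic bundles, *Invent. Math.*, 2025, arXiv:2408.14775.

[26] A. Perego and A. Rapagnetta, Irreducible symplectic varieties from moduli spaces of sheaves on K3 and Abelian surfaces, arXiv:1802.01182.

[27] J. P. Pridham, Semiregularity as a consequence of Goodwillie's theorem, *Forum Math. Sigma*, 12, 2024.

[28] L. Taelman, Derived equivalences of hyperkähler varieties, *Geom. Topol.*, 27, 2023.

[29] M. Verbitsky, Tri-analytic subvarieties of hyperkähler manifolds, *Geom. Funct. Anal.*, 5, 1995.
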